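\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\tr}{tr}

\title{A Short Proof of the Robust Radical\\ Sylvester-Gallai Theorem for Quadratics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the robust radical Sylvester-Gallai theorem of Garg, Oliveira and Sengupta. Let $\cF$ be a finite set of pairwise non-proportional irreducible forms of degree at most $2$. Suppose that for each $F\in\cF$, at least a $\delta$ fraction of the other forms $G\in\cF$ are such that $\rad(F,G)$ contains a third element of $\cF$. We show that
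\[
\dim\spn_{\bC}\cF=O(1/\delta^{2}).
\]
The original bound was $O(1/\delta^{54})$, and the exponent $2$ is optimal. The proof studies the gradients of the forms along a generic plane. It uses no classification of ideals generated by two quadratics and no earlier Sylvester-Gallai theorem, and it extends to forms of any bounded degree.
\end{abstract}

\section{Introduction}

Consider a finite set of points in which every line through two of the points passes through a third. Answering a question of Sylvester, Melchior \cite{Mel40} and Gallai \cite{Gal44} showed that over the reals such a set lies on a line. Over the complex numbers it lies in a plane, by a theorem of Kelly \cite{Kel86}. Two extensions of these results are relevant here.

\paragraph{Robust configurations.}
One may ask only that each point be collinear with a third point for a $\delta$ fraction of the choices of the second point. Motivated by locally correctable codes, Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY11} proved that such a set has dimension $O(1/\delta^2)$. Dvir, Saraf and Wigderson \cite{DSW14a} obtained the optimal order $O(1/\delta)$.

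\paragraph{Configurations of higher degree.}
In his approach to identity testing for depth-four circuits, Gupta \cite{Gup14} replaced points by irreducible forms, and the line through two points by the radical of the ideal generated by two forms. He conjectured that these configurations have bounded transcendence degree, and Shpilka \cite{Shp20} proved this for quadratics. Garg, Oliveira and Sengupta \cite{GOS22} and, independently, Peleg and Shpilka \cite{PS22} then proved robust versions of Shpilka's theorem. Both proofs require a long case analysis. The purpose of this paper is to remove it.

\subsection{Main result}

A \emph{form} is a homogeneous polynomial. We work with the configurations defined in \cite{GOS22}.

\begin{definition}\label{def:config}
Let $0<\delta\le 1$, and let $\cF=\{F_1,\dots,F_m\}\subset\bC[x_1,\dots,x_n]$ consist of pairwise non-proportional irreducible forms of degree $1$ or $2$. An index $j\ne i$ is a \emph{partner} of $i$ if $F_k\in\rad(F_i,F_j)$ for some $k\notin\{i,j\}$. The set $\cF$ is a \emph{$(\delta,2)$-radical Sylvester-Gallai configuration} if every index has at least $\delta(m-1)$ partners.
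\end{definition}

\begin{theorem}\label{thm:main}
A $(\delta,2)$-radical Sylvester-Gallai configuration $\cF$ has transcendence degree $r\le 2016/\delta$, and
\[
\dim\spn_\bC\cF\le\binom{r+2}{2}=O(1/\delta^2).
\]
\end{theorem}

This contains the main theorem of \cite{GOS22}, which is the bound $O(1/\delta^{54})$ under the same hypothesis.\footnote{The result transfers to any algebraically closed field of characteristic zero, since the field generated by the coefficients of $\cF$ embeds in $\bC$.} Both bounds in Theorem~\ref{thm:main} are optimal up to constant factors (Appendix~\ref{app:tight}).

\subsection{High-level ideas of the proof of Theorem~\ref{thm:main}}

Restrict the forms to a generic plane, so that $F_i$ becomes a line or a smooth conic $C_i$. Let $W_i\subseteq\bC^n$ be the span of the gradients of $F_i$ at the points of this plane. Whatever the rank of $F_i$, the space $W_i$ has dimension at most $3$. By the Jacobian criterion, it suffices to bound $\dim(W_1+\dots+W_m)$.

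The key observation is that \emph{when three curves pass through a point, the gradient of one of the forms there lies in the sum of the spaces of the other two}. This holds even if the curves are tangent. Every radical dependency therefore gives a linear dependency among the $W_i$, and we never need to know which kind of radical dependency it was.

Next we factor out a subspace $U$ of dimension $O(1/\delta)$ and choose an inner product on the quotient in which each $W_i$ is close in angle to only a few others. In a linearly dependent triple, two of the spaces must be close. If some $W_i$ survived in the quotient, a double count would then produce an index with too few partners. Hence every $W_i$ lies in $U$.

\subsection{Related work}

\paragraph{Comparison with \cite{GOS22} and \cite{PS22}.}
The proof in \cite{GOS22} classifies ideals generated by two quadratics, drawing on the classification of primary ideals in \cite{MM18}. It divides the quadratics into four families and controls each one by a separate construction of a ``clean'' algebra. It also invokes the linear theorem of \cite{DSW14a} and the bound for locally correctable codes of \cite{BDWY11}. The proof in \cite{PS22} starts from Shpilka's three-case structure theorem and gives $O(1/\delta^{16})$. It is written for configurations without linear forms, and the extension to linear forms is stated without proof. These are the two proofs we know of, and we use none of their intermediate results.

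\paragraph{Higher degree.}
For $\delta=1$, the radical theorem was proved in every degree by Oliveira and Sengupta \cite{OS23}, using strong algebras. Its product variant was proved by Garg, Oliveira and Sengupta \cite{GOS25}. In Appendix~\ref{app:degree} our argument gives robust versions of both, with explicit bounds.

\paragraph{Sources of the techniques.}
Section~\ref{sec:scaling} adapts known ideas, although we prove everything it contains. The scaling lemma is a variant of results of Barthe \cite{Bar98} and of Bennett, Carbery, Christ and Tao \cite{BCCT08}, and its first step follows the method of \cite[Proposition~5.2]{BCCT08}. Playing such a scaling against the correlations forced by dependent triples is an idea from \cite{DSW14b}. Dvir and Hu \cite{DH16} combined scaling with quotients for arrangements of subspaces. Our choice of $U$ is the subspace analogue of a choice made for vectors by Kroeker and Lund \cite{KL26}. Dvir, Garg, Oliveira and Solymosi \cite{DGOS18} applied scaling to the linear conditions obtained by differentiating incidences, which is close in spirit to our use of Lemma~\ref{lem:triple}. Lemma~\ref{lem:span} is a form of the variable reduction of Beecken, Mittmann and Saxena \cite{BMS13}.

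What we believe to be new is the reduction of the nonlinear problem to the spaces $W_i$, together with the count in Section~\ref{sec:proof}. The Sylvester-Gallai theorems for subspaces in \cite{DH16,DGOS18} do not apply to these spaces: the $W_i$ may intersect, and $W_j+W_k$ may contain only part of $W_i$.

\subsection{Organization}

Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:plane} treats the generic plane, and Section~\ref{sec:scaling} contains the linear algebra. We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof} and list open problems in Section~\ref{sec:conclusion}. The proof does not depend on the appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and derivations}

We write $[m]=\{1,\dots,m\}$, and $v\cdot w=\sum_l v_lw_l$ for $v,w\in\bC^n$. A vector $v$ \emph{annihilates} a subspace $W$ if $v\cdot w=0$ for all $w\in W$. A vector $w$ lies in $W$ exactly when $v\cdot w=0$ for every $v$ annihilating $W$. By adding unused variables, we assume $n\ge3$.

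A \emph{derivation} of $\bC$ is an additive map $D:\bC\to\bC$ with $D(\alpha\beta)=\alpha D\beta+\beta D\alpha$. We need two textbook facts \cite[Chapter~VIII, \S5]{Lan02}.
\begin{enumerate}
\item[(D1)] If $\alpha_1,\dots,\alpha_N$ are algebraically independent over a subfield $K\subset\bC$, then there is a derivation of $\bC$ that vanishes on $K$ and takes any prescribed values on $\alpha_1,\dots,\alpha_N$.
\item[(D2)] The kernel of a derivation of $\bC$ is an algebraically closed subfield of $\bC$.
\end{enumerate}
The first holds because, in characteristic zero, a derivation can be prescribed freely on a transcendence basis. The second follows by applying $D$ to the minimal equation of an element algebraic over the kernel.

\subsection{Gradients and linear span}

The \emph{Jacobian criterion} states that the transcendence degree of $F_1,\dots,F_m\in\bC[x_1,\dots,x_n]$ equals the maximum over $q\in\bC^n$ of $\dim\spn\{\nabla F_1(q),\dots,\nabla F_m(q)\}$ (see, e.g., \cite{BMS13}).

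\begin{lemma}\label{lem:span}
If $F_1,\dots,F_m$ have degree at most $d$ and transcendence degree $r$, then their linear span has dimension at most $\binom{r+d}{d}$.
\end{lemma}

\begin{proof}
Let $\varphi=(F_1,\dots,F_m):\bC^n\to\bC^m$. The Zariski closure $Y$ of its image is irreducible of dimension $r$. Choose a point where the differential of $\varphi$ has rank $r$, and an $r$-dimensional affine subspace $H$ through that point along which this differential is injective. Then the closure of $\varphi(H)$ has dimension $r$, so it equals $Y$. A linear function that vanishes on $\varphi(H)$ therefore vanishes on $\varphi(\bC^n)$. In other words, restriction to $H$ embeds the span of the $F_i$ in the space of polynomials of degree at most $d$ in $r$ variables.
\end{proof}

\section{Structural Results on a Generic Plane}\label{sec:plane}

Let $F_1,\dots,F_m$ be pairwise non-proportional irreducible forms of degree at most $2$, and let $K$ be the countable field generated by their coefficients. Fix $a_1,a_2,a_3\in\bC^n$ whose $3n$ coordinates are algebraically independent over $K$. Thus no nonzero polynomial over $K$ vanishes at $(a_1,a_2,a_3)$. For $t=(t_1,t_2,t_3)$, define
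\[
f_i(t)=F_i(t_1a_1+t_2a_2+t_3a_3),\qquad
g_i(t)=(\nabla F_i)(t_1a_1+t_2a_2+t_3a_3)\in\bC^n,
\]
and
\[
C_i=\{f_i=0\}\subset\bP^2,\qquad W_i=\spn\{g_i(t):t\in\bC^3\}.
\]
The map $g_i$ is constant if $F_i$ is linear, and linear if $F_i$ is quadratic. Hence $\dim W_i\le3$. For $p\in\bP^2$, the vector $g_i(p)$ is defined up to a nonzero scalar.

\begin{lemma}\label{lem:generic}
If two or three of the $F_i$ are linearly independent, then so are the corresponding $f_i$. The curves $C_i$ are distinct lines and smooth conics. Any two of them have at least one and at most four common points.
\end{lemma}

\begin{proof}
Given $e\le3$ independent forms, their $e\times e$ matrix of values at some $e$ points is nonsingular. Its determinant is a polynomial over $K$ in those points, so it is also nonzero at $a_1,\dots,a_e$. Similarly, the symmetric matrix of an irreducible quadratic has rank at least $3$, so its restriction to some three vectors has nonzero determinant. The same then holds for $a_1,a_2,a_3$. The last claim is B\'ezout's theorem.
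\end{proof}

The next lemma is the heart of the proof. Informally, if a motion of the plane does not move $C_j$ or $C_k$, then it does not move their common points, so it cannot change the value of $f_i$ at a point where all three curves meet.

\begin{lemma}[Three curves through a point]\label{lem:triple}
If $i,j,k$ are distinct and $p\in C_i\cap C_j\cap C_k$, then $g_i(p)\in W_j+W_k$.
\end{lemma}

\begin{proof}
By symmetry among the three coordinates, assume $p=(p_1,p_2,1)$. Let $v$ annihilate $W_j+W_k$. We must show that $v\cdot g_i(p)=0$.

By (D1) there is a derivation $D$ vanishing on $K$ with $Da_1=Da_2=0$ and $Da_3=v$, coordinate by coordinate. Let $D$ act on polynomials in $t$ through their coefficients. The chain rule gives
\begin{equation}\label{eq:chain}
(Df_l)(t)=t_3\,\bigl(v\cdot g_l(t)\bigr)\qquad\text{for all } l\in[m].
\end{equation}
In particular $Df_j=Df_k=0$, so the coefficients of $f_j$ and $f_k$ lie in the field $\ker D$. The system $f_j(t_1,t_2,1)=f_k(t_1,t_2,1)=0$ has finitely many solutions, so its solutions are algebraic over $\ker D$. By (D2), $Dp_1=Dp_2=0$. Applying $D$ to the equation $f_i(p)=0$ now gives $(Df_i)(p)=0$, which by \eqref{eq:chain} says that $v\cdot g_i(p)=0$.
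\end{proof}

We also need a dependency for curves that meet a conic only at prescribed points.

\begin{lemma}[Prescribed intersections]\label{lem:classes}
Let $C_i$ be a conic and let $T\subset C_i$ have at most two points. The indices $j\ne i$ with $C_i\cap C_j\subseteq T$ can be divided into at most $8$ classes, so that $W_i\subseteq W_j+W_k$ whenever $j\neq k$ are in the same class.
\end{lemma}

\begin{proof}
Parametrize $C_i$ by $[y:z]\in\bP^1$ using three binary quadratics, in such a way that $T\subseteq\{yz=0\}$. Each $f_j$ in question pulls back to a nonzero multiple of a monomial $y^\alpha z^\beta$ with $\alpha+\beta=2\deg f_j\in\{2,4\}$. There are $8$ such monomials, and they define the classes.

If $j\ne k$ are in the same class, then $\deg f_j=\deg f_k$, and $f_j-\gamma f_k$ vanishes on $C_i$ for some $\gamma\in\bC$. This form is nonzero and has degree at most $2$, so it is a nonzero scalar multiple of $f_i$. By Lemma~\ref{lem:generic}, the forms $F_i,F_j,F_k$ are linearly dependent. Hence $F_i\in\spn\{F_j,F_k\}$, and taking gradients gives the claim.
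\end{proof}

\section{Scaling Arrangements of Subspaces}\label{sec:scaling}

In this section $W_1,\dots,W_m$ are arbitrary subspaces. We first show that if they are not concentrated in any subspace, then in a suitable inner product they are not concentrated near any direction.

\begin{lemma}[Scaling]\label{lem:scaling}
Let $W_1,\dots,W_m\subseteq\bC^N$ and $\lambda>0$ satisfy $\sum_i\dim(W_i\cap E)\le\lambda\dim E$ for every subspace $E$. Then there is a Hermitian inner product on $\bC^N$ in which the orthogonal projections $P_i$ onto the $W_i$ satisfy $\sum_i\|P_iu\|^2\le2\lambda$ for every unit vector $u$.
\end{lemma}

\begin{proof}
We may discard the $W_i$ that are zero. Let $B_i$ be a matrix whose columns form a basis of $W_i$. For positive definite Hermitian matrices $X$ with all eigenvalues at most $1$, put
\[
\Phi(X)=\lambda\ln\det X-\sum_i\ln\det(B_i^*XB_i).
\]

\emph{Step 1: $\Phi$ is bounded above.} Suppose that $\Phi(X)\to\infty$ along a sequence. Write each term as $X=R^*\operatorname{diag}(\mu_1,\dots,\mu_N)R$, with $R$ unitary and $0<\mu_1\le\dots\le\mu_N\le\mu_{N+1}:=1$. Passing to a subsequence, assume that $R$ converges to a unitary matrix $R_\infty$. Let $E_b$ be the $b$-dimensional space of vectors $u$ such that the last $N-b$ coordinates of $R_\infty u$ vanish.

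Let $I_i\subseteq[N]$ index the rows of $R_\infty B_i$ that are not in the span of the rows below them. These rows form a nonsingular square matrix. The last $N-b$ rows of $R_\infty B_i$ have rank $\dim W_i-\dim(W_i\cap E_b)$, and therefore
\[
|I_i\cap[b]|=\dim(W_i\cap E_b).
\]
Along the sequence, the minor of $RB_i$ on the rows $I_i$ tends to a nonzero limit. Keeping only this term in the Cauchy--Binet formula gives $\ln\det(B_i^*XB_i)\ge\sum_{l\in I_i}\ln\mu_l-O(1)$. Summation by parts now yields
\begin{align*}
\Phi(X)&\le O(1)+\lambda\sum_{l=1}^N\ln\mu_l-\sum_i\sum_{l\in I_i}\ln\mu_l\\
&=O(1)+\sum_{b=1}^N\Bigl(\lambda b-\sum_i\dim(W_i\cap E_b)\Bigr)\ln\frac{\mu_b}{\mu_{b+1}}.
\end{align*}
In the last sum each bracket is nonnegative and each logarithm is nonpositive. This contradicts $\Phi(X)\to\infty$.

\emph{Step 2: a near-maximizer works.} Choose $X$ with $\Phi(X)\ge\sup\Phi-\lambda/4$, and use the inner product that it defines. Given a unit vector $u$, let $X'$ be the matrix of the Hermitian form $\|w\|^2-\frac12|\langle w,u\rangle|^2$. Then $0\prec X'\preceq X$, so $X'$ is in the domain of $\Phi$. Passing from $X$ to $X'$ halves $\det X$ and multiplies $\det(B_i^*XB_i)$ by $1-\frac12\|P_iu\|^2$, as one sees in orthonormal bases. Hence
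\[
\frac\lambda4\ge\Phi(X')-\Phi(X)
=-\lambda\ln2-\sum_i\ln\Bigl(1-\tfrac12\|P_iu\|^2\Bigr)
\ge-\lambda\ln2+\frac12\sum_i\|P_iu\|^2.
\]
Since $\frac14+\ln2<1$, the lemma follows.
\end{proof}

We will use scaling only through the following consequence: modulo a small subspace, every dependent triple contains an edge of one sparse graph.

\begin{proposition}\label{prop:graph}
Let $W_1,\dots,W_m\subseteq\bC^n$ have dimension at most $s$, where $s\geq 1$, and let $\Delta>0$. There are a subspace $U$ with $\dim U\le8s^2m/\Delta$ and a graph $G$ on the vertex set $A=\{i:W_i\not\subseteq U\}$ such that:
\begin{enumerate}
\item every vertex of $G$ has degree at most $\Delta-1$;
\item if $i,j,k\in[m]$ are distinct and $W_i\cap(W_j+W_k)\not\subseteq U$, then two of $i,j,k$ are adjacent in $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\lambda=\Delta/(8s)$, and choose $U$ to maximize $\sum_i\dim(W_i\cap U)-\lambda\dim U$. Comparing with the zero subspace gives $\dim U\le sm/\lambda=8s^2m/\Delta$. Let $\overline W_i$ be the image of $W_i$ in $\bC^n/U$. For any subspace $U'\supseteq U$, maximality gives
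\[
\sum_i\dim\bigl(\overline W_i\cap(U'/U)\bigr)
=\sum_i\bigl(\dim(W_i\cap U')-\dim(W_i\cap U)\bigr)\le\lambda\dim(U'/U).
\]
So Lemma~\ref{lem:scaling} provides an inner product on $\bC^n/U$, with projections $P_i$ onto the $\overline W_i$. Join distinct $i,j\in A$ if there are unit vectors $u\in\overline W_i$ and $u'\in\overline W_j$ with $|\langle u,u'\rangle|\ge\frac12$.

For the first property, fix $i\in A$. The trace $\tr(P_iP_j)$ is the sum of $\|P_ju\|^2$ over any orthonormal basis of $\overline W_i$. Thus these traces are nonnegative and $\sum_j\tr(P_iP_j)\le2\lambda s=\Delta/4$. The index $i$ and each of its neighbors contribute at least $\frac14$, so $i$ has at most $\Delta-1$ neighbors.

For the second, the hypothesis gives three vectors, one in each of $\overline W_i,\overline W_j,\overline W_k$, that sum to zero and are not all zero. Let $w$ be the longest, and let $w',w''$ be the others. Since $\|w\|^2=-\langle w,w'\rangle-\langle w,w''\rangle$, we may assume $|\langle w,w'\rangle|\ge\frac12\|w\|^2$. Then $w'\ne0$ and $|\langle w,w'\rangle|\ge\frac12\|w\|\|w'\|$, so the two corresponding indices are adjacent.
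\end{proof}

\section{Proof of the Robust Sylvester-Gallai Theorem}\label{sec:proof}

Let $\cF$ be a $(\delta,2)$-radical Sylvester-Gallai configuration, with $C_i$, $g_i$ and $W_i$ as in Section~\ref{sec:plane}. Apply Proposition~\ref{prop:graph} with $s=3$ and $\Delta=\delta m/28$. We obtain $U$, $A$ and $G$, with
\[
\dim U\le 2016/\delta.
\]
Our goal is to show that $A$ is empty.

Call a point $p\in C_i$ \emph{good for $i$} if $g_i(p)\notin U$. Call a partner $j$ of $i$ \emph{good} if $C_i\cap C_j$ contains a point that is good for $i$, and \emph{bad} otherwise.

\subsection{Controlling good partners}

\begin{lemma}\label{lem:good}
If $A\ne\emptyset$, then some $i\in A$ has at most $12(\Delta-1)$ good partners.
\end{lemma}

\begin{proof}
Consider a point $p$ that lies on $n_p\ge3$ of the curves. Among the indices of these curves, let $\alpha_p$ be the number for which $p$ is good, and let $e_p$ be the number of pairs that are edges of $G$.

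Suppose that $p$ is good for $i$, and that $C_j,C_k$ are two other curves through $p$. By Lemma~\ref{lem:triple}, the vector $g_i(p)\notin U$ lies in $W_i\cap(W_j+W_k)$, so $\{i,j,k\}$ contains an edge. An edge lies in $n_p-2$ triples of curves through $p$, and each triple allows at most three choices of $i$. Therefore
\[
\alpha_p\binom{n_p-1}{2}\le3(n_p-2)e_p,\qquad\text{that is,}\qquad \alpha_p(n_p-1)\le6e_p.
\]

If $j$ is a partner of $i$, then every point of $C_i\cap C_j$ lies on a third curve. So the number of pairs $(i,j)$ in which $j$ is a good partner of $i$ is at most
\[
\sum_{p:\,n_p\ge3}\alpha_p(n_p-1)\le6\sum_{p:\,n_p\ge3}e_p\le24\,|E(G)|\le12(\Delta-1)|A|.
\]
The middle inequality holds because two curves share at most four points. Averaging over $i\in A$ proves the lemma.
\end{proof}

\subsection{Controlling bad partners}

\begin{lemma}\label{lem:bad}
Every $i\in A$ has at most $8(2\Delta-1)$ bad partners.
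\end{lemma}

\begin{proof}
Since $G$ has a vertex, $\Delta\ge1$. If $F_i$ is linear, then $g_i$ is a constant vector outside $U$. Every point of $C_i$ is then good for $i$, and every curve meets $C_i$, so there are no bad partners.

If $F_i$ is quadratic, then $g_i^{-1}(U)$ is a proper subspace of $\bC^3$. The points of $C_i$ that are not good for $i$ thus lie on a line, so there are at most two of them. Lemma~\ref{lem:classes} divides the bad partners into at most $8$ classes.

Fix a class. At most $\Delta-1$ of its members are adjacent to $i$. Any two of the remaining members $j,k$ are adjacent to each other, because $W_i\cap(W_j+W_k)=W_i\not\subseteq U$. By the degree bound, there are at most $\Delta$ remaining members. So the class has at most $2\Delta-1$ members.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
If $A\ne\emptyset$, then by Lemmas~\ref{lem:good} and~\ref{lem:bad} some index has at most
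\[
12(\Delta-1)+8(2\Delta-1)=\delta m-20<\delta(m-1)
\]
partners, contrary to Definition~\ref{def:config}. Hence every $W_i$ lies in $U$. In particular, $\nabla F_i(a_1)\in U$ for all $i$. The minors of the Jacobian matrix of $\cF$ are polynomials over $K$, so this matrix attains its maximal rank at $a_1$. By the Jacobian criterion, $\cF$ has transcendence degree $r\le\dim U\le2016/\delta$. Lemma~\ref{lem:span} then gives $\dim\spn_\bC\cF\le\binom{r+2}{2}$.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:conclusion}

Gradients along a generic plane reduce the robust radical Sylvester-Gallai theorem to a count of angles between subspaces of dimension at most three, and they give the optimal dependence on $\delta$. We end with three questions.

First, Peleg and Shpilka \cite{PS22} suggested that a configuration consisting only of irreducible quadratics spans a space of dimension $O(1/\delta)$. Theorem~\ref{thm:main} gives this bound for the transcendence degree. Our lower bound for the span uses linear forms, so it does not settle their question.

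Second, the constant in Theorem~\ref{thm:degree} below is exponential in $d^2$, and the only exponential loss is the number of classes of bad partners. Is the transcendence degree at most $\mathrm{poly}(d)/\delta$?

Third, one can restrict to a generic subspace of higher dimension in place of a plane. It would be interesting to know whether this handles radicals of ideals with three or more generators, which arise in identity testing \cite{Gup14}.

\appendix

\section{Tightness of Theorem~\ref{thm:main}}\label{app:tight}

\begin{proposition}
Let $0<\delta\le1/15$ and $k=\lfloor1/(5\delta)\rfloor$. There is a $(\delta,2)$-radical Sylvester-Gallai configuration with transcendence degree at least $k$ whose span has dimension at least $k^2$.
\end{proposition}

\begin{proof}
Take variables $y,z,w,u_1,\dots,u_k,v_1,\dots,v_k$. For $a,b,c\in[k]$, put
\[
Q_{ab}=yz+u_av_b,\qquad R_{ac}=yz+c\,u_aw,\qquad L_{bc}=v_b-c\,w.
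\]
These are $m=3k^2$ pairwise non-proportional irreducible forms. For fixed $a$, the $k\ge3$ forms $R_{ac}$ lie in a two-dimensional space, so each has at least $k-1$ partners. The same holds for the forms $L_{bc}$ with $b$ fixed. Since $R_{ac}=Q_{ab}-u_aL_{bc}$, each of $L_{b1},\dots,L_{bk}$ is a partner of $Q_{ab}$. For $k\ge3$ we have $k-1\ge(3k^2-1)/(5k)\ge\delta(m-1)$, so this is a configuration. The $k^2$ forms $Q_{ab}$ are linearly independent, and the $k$ forms $L_{b1}$ are algebraically independent.
\end{proof}

\section{Higher Degree and Products}\label{app:degree}

Section~\ref{sec:proof} used only one property of partners: each of their common zeros is a zero of some third form. The third form may depend on the point. The proof therefore also gives a robust theorem under the product condition of \cite{GOS25}, and with a few changes it works in every degree.

\begin{theorem}\label{thm:degree}
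Let $\cF=\{F_1,\dots,F_m\}$ consist of pairwise non-proportional irreducible forms of degree at most $d$, and let $0<\delta\le1$. Suppose that for each $i$ there are at least $\delta(m-1)$ indices $j\ne i$ with
\[
\prod_{k\ne i,j}F_k\in\rad(F_i,F_j).
\]
Then $\cF$ has transcendence degree $r\le8\binom{d+1}{2}^2M/\delta$, where $M=3d^2+2\cdot4^{d^2}$. Moreover, $\dim\spn_\bC\cF\le\binom{r+d}{d}$.
\end{theorem}

\begin{proof}
Call the indices $j$ in the statement the partners of $i$. Define $f_i,g_i,C_i,W_i$ as in Section~\ref{sec:plane}, and write $d_i=\deg F_i$.

\emph{The plane.} We use two standard facts. The reducible ternary forms of a given degree, together with $0$, form a Zariski closed set defined over $\mathbb Q$. Also, by Bertini's theorem \cite{Jou83}, an irreducible complex form in $n\ge3$ variables remains irreducible on a general three-dimensional subspace. It follows that every $f_i$ is irreducible. The independence claim of Lemma~\ref{lem:generic} holds with the same proof, so the $C_i$ are distinct and any two share at most $d^2$ points. Lemma~\ref{lem:triple} also holds with the same proof.

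The coordinates of $g_i$ are ternary forms of degree $d_i-1$, so $\dim W_i\le s:=\binom{d+1}{2}$. Apply Proposition~\ref{prop:graph} with $\Delta=\delta m/M$, define good and bad partners as before, and suppose that $A\ne\emptyset$.

\emph{Good partners.} Replace four by $d^2$ in the proof of Lemma~\ref{lem:good}. This gives an index $i\in A$ with at most $3d^2(\Delta-1)$ good partners.

\emph{Bad partners.} Choose $v_0$ that annihilates $U$ but not $W_i$. Then $h=v_0\cdot g_i$ is a nonzero form of degree $d_i-1$, so it is not divisible by $f_i$. It vanishes at every point of $C_i$ that is not good for $i$. On the normalization $\widetilde C_i$ of $C_i$, the form $h$ has at most $d(d-1)$ zeros. For each bad partner $j$, the form $f_j$ cuts out an effective divisor on $\widetilde C_i$ of degree $d_id_j\le d^2$, supported on these zeros. There are at most $\binom{d^2+d(d-1)}{d^2}\le4^{d^2}$ such divisors, and we divide the bad partners into classes accordingly.

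We claim that $W_i\subseteq W_j+W_k$ whenever $j\ne k$ are in the same class. Here $d_j=d_k$, and $f_j/f_k$ has no zeros or poles on $\widetilde C_i$, so it is a constant $\gamma$. Thus $f_i$ divides the nonzero form $f_j-\gamma f_k$. If $d_i=d_j$, we conclude as in Lemma~\ref{lem:classes}.

Otherwise $d_i<d_j$, and $f_j-\gamma f_k$ is reducible. Let $v$ annihilate $W_j+W_k$, take $D$ as in the proof of Lemma~\ref{lem:triple}, and put $L=\ker D$. This algebraically closed field contains the coefficients of $f_j$ and $f_k$. The set of $\tau\in\bC$ for which $f_j-\tau f_k$ is reducible is Zariski closed, is defined over $L$, and omits $0$. So it is a finite subset of $L$, and $\gamma\in L$. The factor $f_i$ is therefore proportional to a form over $L$. Its coefficient of $t_1^{d_i}$ is $F_i(a_1)$, a nonzero element of $L$, so all its coefficients lie in $L$. By \eqref{eq:chain}, $v$ annihilates $W_i$. This proves the claim.

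\emph{Conclusion.} As in Lemma~\ref{lem:bad}, each class has at most $2\Delta-1$ members. Hence $i$ has at most
\[
3d^2(\Delta-1)+4^{d^2}(2\Delta-1)<\delta m-1\le\delta(m-1)
\]
partners, a contradiction. So $A=\emptyset$, and as before $r\le\dim U\le8s^2M/\delta$. Lemma~\ref{lem:span} gives the bound on the span.
\end{proof}

\end{document}
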